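\documentclass[11pt, a4paper]{amsart}
\usepackage{a4wide, amssymb, amsmath, amsthm, enumitem}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
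\newcommand{\sS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Nm}{\mathrm N}
\newcommand{\pz}{\pi_0^{\A^1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Morel's conjecture and ruled surfaces over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide, over any field, which smooth projective birationally ruled surfaces have an $\A^1$-invariant sheaf of $\A^1$-connected components. Invariance fails exactly when the surface is geometrically ruled over a curve of positive genus with some fiber having precisely two components. In particular, Morel's conjecture is false for smooth projective complex surfaces, contrary to a theorem of Balwe and Sawant. We also prove that the naive and the genuine sheaves of $\A^1$-connected components of a birationally ruled surface always agree. This settles the conjectures of Morel and of Asok--Morel on these sheaves for all smooth projective surfaces over fields of characteristic $0$.
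\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field and let $\sH(k)$ be the $\A^1$-homotopy category of Morel and Voevodsky \cite{MV}. The most basic invariant of an object $\mathcal X$ of $\sH(k)$ is its sheaf of $\A^1$-connected components $\pz(\mathcal X)$, the Nisnevich sheafification of $U\mapsto \Hom_{\sH(k)}(U,\mathcal X)$. This presheaf is $\A^1$-invariant by construction. Morel proved that the higher homotopy presheaves stay $\A^1$-invariant after sheafification, and predicted the same in degree zero \cite[Conjecture 1.12]{Morel}.

\begin{conjecture}[Morel]\label{conj}
The sheaf $\pz(\mathcal X)$ is always $\A^1$-invariant.
\end{conjecture}

Ayoub \cite{Ayoub} has found counterexamples among general spaces. The conjecture holds for curves, for $H$-groups \cite{Choudhury} and for proper non-uniruled surfaces \cite{BHS}; smooth affine complex surfaces are treated in \cite{CMR}. The main theorem of Balwe and Sawant \cite[Theorem 1.2]{BS1} asserts it for birationally ruled surfaces over an algebraically closed field of characteristic $0$, and they raise the problem of arbitrary fields. Their theorem turns out to be incorrect as stated. Our main result gives the exact answer over every field.

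\begin{theorem}\label{main}
Let $X$ be a smooth projective surface over a field $k$ such that $X_{\bar k}$ is birationally ruled. Then $\pz(X)$ fails to be $\A^1$-invariant if and only if $X_{\bar k}$ is not rational and some fiber of its ruling has exactly two irreducible components.
\end{theorem}

For instance, if $C$ is an elliptic curve, the blowup of $C\times\P^1$ at one rational point violates Conjecture \ref{conj}. This is a counterexample of the least possible dimension. Blowing up a second point in the same fiber restores $\A^1$-invariance.

Let $\sS(X)$ be the sheaf of $\A^1$-chain connected components of $X$ and let $\sL(X)=\varinjlim_n \sS^n(X)$ be the universal $\A^1$-invariant quotient of $X$. Asok and Morel conjectured that $\sS(X)\to\pz(X)$ is an isomorphism for smooth $X$ \cite[Conjecture 2.2.8]{AM}. This fails for certain smooth proper varieties of dimension greater than two \cite[Section 4]{BHS}. We obtain Theorem \ref{main} together with the following computation.

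\begin{theorem}\label{main2}
Let $X$ be as in Theorem \ref{main}. Then:
\begin{enumerate}[label=$(\alph*)$]
\item the morphism $\sS(X)\to\pz(X)$ is an isomorphism;
\item the morphism $\sS^2(X)\to\sL(X)$ is an isomorphism.
\end{enumerate}
\end{theorem}

For a proper non-uniruled surface over a perfect field, $\sS(X)=\pz(X)=\sL(X)$ by \cite[Theorem 3.14, Corollary 3.15]{BHS}. In characteristic $0$ a uniruled surface is geometrically birationally ruled, so we get a complete answer there.

\begin{corollary}\label{cor}
Let $X$ be any smooth projective surface over a field of characteristic $0$. Then $\sS(X)=\pz(X)$ and $\sS^2(X)=\sL(X)$. The sheaf $\pz(X)$ is $\A^1$-invariant if and only if $X_{\bar k}$ has no ruling over a curve of positive genus with a two-component fiber.
\end{corollary}

In characteristic $p$ there are also uniruled surfaces which are not birationally ruled. We do not determine $\pz$ for these, but we show that some of them violate Conjecture \ref{conj} (Proposition \ref{charp}). So the last assertion of Corollary \ref{cor} does not extend to any positive characteristic.

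Here is the source of the failure. Near the node of a two-component fiber the ruling has the form $(z_1,z_2)\mapsto z_1z_2$. Consider two points $(r_1,r_2)$ and $(\lambda r_1,\lambda^{-1}r_2)$ with values in a smooth henselian local ring, where $r_1,r_2$ are nonzero non-units and $\lambda$ is a unit. We show that
\begin{equation}\label{criteria}
\begin{aligned}
&\text{they agree in $\sS(X)$, or in $\pz(X)$} &&\iff\quad \lambda-1\in\sqrt{(r_1)}+\sqrt{(r_2)},\\
&\text{they agree in $\sS^2(X)$, or in $\sL(X)$} &&\iff\quad \lambda-1\in\sqrt{(r_1,r_2)}.
\end{aligned}
\end{equation}
Over algebraically closed fields of characteristic $0$, the criteria for $\sS$ and for $\sS^2$ are due to Balwe and Sawant (\cite[Proposition 4.10]{BS2} and \cite[proof of Proposition 5.3]{BS1}). What changes is the position of $\pz(X)$, which they identify with $\sS^2(X)$. Remark \ref{error} locates the faulty step. Our results also correct \cite[Theorem 2]{BS2}, which states that $\sS(X)\neq\sS^2(X)$ for every non-minimal irrational ruled surface: a two-component fiber is needed. We use no result of \cite{BS1, BS2}, but we take from them two ideas, namely to fix the morphism to the base curve, and to use the pullback of an exceptional divisor as a homotopy invariant.

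The article is organized as follows. Section \ref{s-prelim} contains formal reductions. Section \ref{s-blowup} gives two criteria for lifting a homotopy through a blowup, both insensitive to the characteristic, and Section \ref{s-geom} sets up local models of ruled surfaces. Fibers with two components are treated in Section \ref{s-two}, where the new invariant takes values in a relative Picard stack. Section \ref{s-rat} deals with geometrically rational surfaces, by lifting affine lines over henselian rings. The proofs are completed in Section \ref{s-gen}.

\subsection*{Conventions and notation}
Surfaces over $k$ are geometrically connected, and $k^s\subset\bar k$ are a separable and an algebraic closure. A \emph{test scheme} is the henselization $U=\Spec R$ of a smooth $k$-scheme at a point. We write $u$, $\fm$ and $\kappa$ for its closed point, maximal ideal and residue field. Sheaves are evaluated on essentially smooth schemes by taking colimits, so their values on test schemes are their stalks. References to \cite{BS1, BS2} follow the numbering of the arXiv versions.

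\section{\texorpdfstring{$\A^1$}{A1}-connected components over a base}\label{s-prelim}

\subsection{Preliminaries}
Let $T$ be a regular noetherian $k$-scheme of finite dimension. A \emph{sheaf over $T$} is a Nisnevich sheaf of sets on the category $Sm/T$ of smooth separated $T$-schemes of finite type. Every $T$-scheme defines one. A \emph{homotopy} between two elements of $\sF(W)$ is an element of $\sF(\A^1_W)$ restricting to them at $0$ and $1$. The equivalence relation so generated is \emph{chain homotopy}, and $\sS(\sF)$ is the sheafification of the presheaf of chain homotopy classes. If $R$ is local, any two points of $\P^1(R)$ are homotopic, since both avoid some third section.

The sheaf $\sL(\sF)=\varinjlim\sS^n(\sF)$ is $\A^1$-invariant, and every morphism from $\sF$ to an $\A^1$-invariant sheaf factors through it \cite[Theorem 2.13, Remark 2.15]{BHS}. The proof is formal and applies over any $T$. For $X\in Sm/k$ there are epimorphisms
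\begin{equation}\label{epis}
X\to\sS(X)\to\pz(X)\to\sL(X)
\end{equation}
(see \cite[\S2, Corollary 3.22]{MV}), and the last one is an isomorphism if and only if $\pz(X)$ is $\A^1$-invariant.

\begin{notation}
Let $\alpha,\beta\in\sF(T)$. We write $\alpha\simeq\beta$ \emph{in $\sF$} if they define the same morphism $T\to\sF$ in $\sH(T)$, and $\alpha\approx\beta$ \emph{in $\sF$} if they agree in $\sL(\sF)(T)$. Chain homotopy implies $\simeq$, and $\simeq$ implies $\approx$.
\end{notation}

Restriction along an essentially smooth morphism $T'\to T$ commutes with $\sS$, by the usual limit argument, and induces a functor $\sH(T)\to\sH(T')$. It therefore preserves all three relations.

\begin{example}\label{rigid}
Let $T_0\subset T$ be a reduced closed subscheme, and let $Z$ be a separated $T_0$-scheme whose geometric fibers receive no nonconstant morphism from $\A^1$. Then $W\mapsto\Hom_{T_0}(W\times_TT_0,Z)$ is an $\A^1$-invariant sheaf over $T$, because $W\times_TT_0$ is reduced.
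\end{example}

\subsection{Passing to fibers}
The following is standard; compare \cite[Section 2.3]{BS1} and \cite[Proposition 3.15]{Hoyois}.

\begin{lemma}\label{fiber}
Let $\phi:\sF\to\sG$ be a morphism of sheaves over $T$ with $\sG$ $\A^1$-invariant. Let $\alpha,\beta\in\sF(T)$ and let $\sF_\alpha\subset\sF$ be the fiber over $\phi(\alpha)$. If $\alpha\approx\beta$ (respectively, $\alpha\simeq\beta$) in $\sF$, then $\beta\in\sF_\alpha(T)$ and $\alpha\approx\beta$ (respectively, $\alpha\simeq\beta$) in $\sF_\alpha$.
\end{lemma}

\begin{proof}
As $\phi$ factors through $\sL(\sF)$, we have $\phi(\alpha)=\phi(\beta)$. A homotopy with one end in $\sF_\alpha$ lies entirely in $\sF_\alpha$. Sheafification is left exact, so $\sS(\sF_\alpha)$ is the fiber of $\sS(\sF)\to\sG$ over $\phi(\alpha)$. By iteration, $\sL(\sF_\alpha)\to\sL(\sF)$ is injective.

The $\A^1$-localization $L_{\A^1}$ is a filtered colimit of alternate applications of the singular construction and of Nisnevich localization \cite[p.~107]{MV}. Both operations fix $\sG$. Both commute with homotopy fibers over $\sG$: the first because it preserves fiber products and $\sG$ is discrete, the second because it is left exact. So $L_{\A^1}(\sF_\alpha)(T)$ is the homotopy fiber of $L_{\A^1}(\sF)(T)\to\sG(T)$. Since $\sG(T)$ is a set, this is a union of connected components of $L_{\A^1}(\sF)(T)$.
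\end{proof}

\begin{lemma}\label{overU}
Let $\pi:X\to C$ be a morphism from a smooth $k$-scheme to a smooth projective curve of positive genus. Let $U$ be a test scheme and $\alpha,\beta\in X(U)$. Put $\gamma=\pi\alpha$ and $X_\gamma=X\times_{C,\gamma}U$.
\begin{enumerate}[label=$(\alph*)$]
\item If $\alpha,\beta$ agree in $\sL(X)(U)$ (respectively, in $\pz(X)(U)$), then $\pi\beta=\gamma$ and $\alpha\approx\beta$ (respectively, $\alpha\simeq\beta$) in the sheaf $X_\gamma$ over $U$.
\item If $\pi\beta=\gamma$ and $\alpha,\beta$ agree in $\sS^n(X_\gamma)(U)$, then they agree in $\sS^n(X)(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restrict along $U\to\Spec k$. This gives $\sS^n(X_U)(U)=\sS^n(X)(U)$, whence (b). In (a) it gives $\alpha\approx\beta$ (respectively, $\alpha\simeq\beta$) in $X_U$, and Lemma \ref{fiber} applies to $X_U\to C_U$.
\end{proof}

\section{Homotopies on a blowup}\label{s-blowup}

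Suppose that $T$ is integral and let $x$ be a nonzero function on $T$. Let $Y$ be a $T$-scheme of finite type and $\sI\subset\sO_Y$ a coherent ideal containing a power of $x$. We denote by $Y^{\sI}\subset Y$ the subsheaf of those $W\to Y$ for which $\sI\sO_W$ is invertible. Since $x$ is a nonzerodivisor on every $W\in Sm/T$, these are the morphisms which lift to the blowup of $\sI$, and the lift is unique.

\subsection{Discrete valuation rings}

\begin{lemma}\label{dvr}
Let $V$ be a discrete valuation ring over $k$ with uniformizer $\varpi$ and closed point $s$. Let $Y\subset\P^1_V$ be an open subscheme containing the generic fiber, and let $\sI\subset\sO_Y$ contain a power of $\varpi$. Let $\Sigma\subset\P^1_s$ be the set of points which lie outside $Y$ or at which $\sI$ is not invertible. Suppose that $\alpha\approx\beta$ in $Y^{\sI}$, and that either $\alpha(s)\in\Sigma$ or $\Sigma$ has at least two geometric points.

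Then $\alpha(s)=\beta(s)$. Moreover, if $y$ is any coordinate on $\P^1_V$ with $y(\alpha)=0$, the homotopy $y=t\,y(\beta)$ belongs to $Y^{\sI}(\A^1_V)$.
\end{lemma}

\begin{proof}
Write $\sI=\varpi^e\sJ$, where the zero set of $\sJ$ is the finite set $\Sigma\cap Y$. Let $W\to Y$ belong to $Y^{\sI}$. The zero set of the invertible ideal $\sJ\sO_W$ is a divisor contained in the smooth fiber $W_s$, so it is open and closed in $W_s$. Thus $W_s\to\P^1_s$ factors through the reduced scheme
\[
Z=(\Sigma\cap Y)\amalg(\P^1_s\setminus\Sigma).
\]
If $\Sigma$ has at least two geometric points, this is a morphism from $Y^{\sI}$ to an $\A^1$-invariant sheaf, by Example \ref{rigid}. If $\alpha(s)\in\Sigma$, we get such a morphism after collapsing the second summand of $Z$ to $s$. In both cases its fiber through $\alpha$ consists of the sections of $Y^{\sI}$ on which $y$ vanishes modulo $\varpi$. In particular $\beta(s)=\alpha(s)$.

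Let $Y_1$ be the projective line over $V$ with coordinate $y_1=y/\varpi$, with the point $\infty$ of the closed fiber removed. It maps to $Y$, and the fiber just described is $Y_1^{\sI_1}$, where $\sI_1=\sI\sO_{Y_1}$. By Lemma \ref{fiber}, $\alpha\approx\beta$ in $Y_1^{\sI_1}$. If $\sI_1$ is invertible, the homotopy $y_1=t\,y_1(\beta)$ lies in $Y_1=Y_1^{\sI_1}$, as required. Otherwise the set $\Sigma$ attached to $(Y_1,\sI_1)$ contains $\infty$ and a further point, so the hypotheses hold again. We conclude by induction on the valuation of $y(\beta)$, the case $y(\beta)=0$ being trivial.
\end{proof}

\subsection{A purity result}

\begin{lemma}\label{purity}
Let $O$ be a discrete valuation ring with uniformizer $x$, and $X_0$ a regular two-dimensional $O$-scheme. Let $X\to X_0$ be a composition of blowups at closed points of the closed fibers. Let $R$ be a regular local ring containing $O$ and $h:\A^1_R\to X_0$ an $O$-morphism. Suppose that $h(0)$ lifts to $X$, and that $h$ lifts to $X$ over $R_\fp$ for every prime $\fp$ of height one containing $x$. Then $h$ lifts to $X$.
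\end{lemma}

\begin{proof}
Lifts are unique, so by induction we may assume that $X$ is the blowup of a single point. The ideal of this point generates an ideal of $R[t]$ which contains $x$ and is locally generated by two elements. As $R[t]$ is factorial, we can write it as $dJ$, where $J$ lies in no prime of height one. The element $d$ divides $x$, so $d\in R$. We must show that $J=R[t]$.

Let $\fp\subset R$ have height at most one. Then $JR_\fp[t]$ is invertible, hence is the unit ideal. Let $J(0)\subset R$ be the image of $J$ under $t\mapsto0$. It is principal because $h(0)$ lifts, and we have just seen that it lies in no prime of height one. So $J(0)=R$.

Suppose that $\fq$ is a prime minimal over $J$. By Krull's theorem it has height at most two, whereas $\fq\cap R$ has height at least two. Hence $\fq=(\fq\cap R)[t]$. This gives $J(0)\subset\fq\cap R$, a contradiction.
\end{proof}

\section{Geometry of ruled surfaces}\label{s-geom}

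In this section $X$ is a smooth projective surface with $X_{\bar k}$ birationally ruled and not rational.

\subsection{The ruling and its fibers}
The surface $X_{\bar k}$ has a unique ruling, over a curve of positive genus. Its irreducible fibers are smooth, and the others are supported on trees of smooth rational curves meeting transversally. A smooth fiber has trivial normal bundle, so it is a smooth point of the Hilbert scheme. Hence some smooth fiber is defined over $k^s$, and a large multiple of the sum of its conjugates defines the ruling $\pi:X\to C$ over $k$. A component of a reducible fiber has negative self-intersection, so it is an isolated reduced point of the Hilbert scheme of $X_{\bar k}$. Therefore all such components, their intersection points and their images in $C$ are defined over $k^s$.

\begin{notation}\label{setup}
Fix a test scheme $U=\Spec R$ and a morphism $\gamma:U\to C$, and put $c=\gamma(u)$. The separable closure of $k$ in $\kappa$ is a finite extension of $k$, which lifts to $R$. Replacing $k$ by it does not change the $U$-scheme $X_\gamma$. So in studying $X_\gamma$ we assume that $k$ is separably closed in $\kappa$. Then $U_{k^s}$ is local and irreducible. Consequently:
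\begin{itemize}
\item[$(*)$] for every $\alpha:U\to X$, the images in $X_{k^s}$ of the closed point and of the generic point of $U_{k^s}$ are fixed by $\mathrm{Gal}(k^s/k)$.
\end{itemize}
If $X_c$ is not smooth, then $c$ is a rational point. We put $O=\sO^h_{C,c}$ in this case, and write $x$ for a uniformizer of $O$ and for its image in $\fm$. This image is nonzero exactly when $\gamma$ is dominant.
\end{notation}

\begin{lemma}\label{trivial}
If $X_c$ is smooth or $\gamma$ is not dominant, any two sections of $X_\gamma\to U$ are chain homotopic.
\end{lemma}

\begin{proof}
If $X_c$ is smooth, $X_\gamma$ is a smooth conic with a section, hence is $\P^1_R$. Otherwise the sections are morphisms $U\to(X_c)_{\rm red}$. Consider the tree whose vertices are the components and the nodes of the geometric fiber, with edges given by incidence. By $(*)$, each section factors through a Galois-fixed vertex. The path between two fixed vertices is fixed pointwise, so it consists of rational points and of smooth conics defined over $k$. Each of these conics has an $R$-point, and so becomes $\P^1$ over $R$.
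\end{proof}

For the rest of this section, $X_c$ is not smooth and $\gamma$ is dominant.

\subsection{Fibers with two components}\label{ss-two}
Suppose that the geometric fiber over $c$ has two components. Then the anticanonical sheaf embeds $X_O$ as a conic in $\P^2_O$, whose closed fiber is geometrically a pair of distinct lines. Let $k'$ be the quadratic \'etale $k$-algebra parametrizing these lines, with conjugation $z\mapsto\bar z$ and norm $\Nm(z)=z\bar z$. The equation of $X_O$ has a nondegenerate binary orthogonal summand, which is similar to the norm form of $O\otimes_kk'$. Thus, in any characteristic,
\begin{equation}\label{conic}
X_O=\{(z:w)\mid \Nm(z)=xw^2\},
\end{equation}
where the variable $z$ takes values in $k'$. The element $x$ is a uniformizer, because $X_O$ is regular at the node $z=x=0$.

Put $R'=R\otimes_kk'$. For $W\in Sm/U$, let $\sD(W)$ be the set of effective Cartier divisors $E\leq\dv(x)$ on $W\otimes_kk'$. This is a sheaf over $U$. It is $\A^1$-invariant, since every component of $\dv(x)$ on $\A^1_W\otimes k'$ is pulled back from $W\otimes k'$. Pulling back the line $\{z=x=0\}\subset X_O\otimes k'$ gives a morphism $X_\gamma\to\sD$. We now describe its fibers.

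Let $Q\cong\P^1_R$ be the scheme of lines in the rank two module $R'$. A point of $Q(W)$ is given by a line bundle $M$ on $W$ and a section $\mu$ of $M\otimes_kk'$ which is \emph{unimodular}, meaning that its two coordinates generate $M$. For $r\in R'$ put
\[
I=\sqrt{rR'},\qquad D=\Spec R'/I,\qquad D_W=D\times_UW\subset W\otimes_kk'.
\]
Let $Q_r\subset Q$ be the open subscheme whose $W$-points are those for which $\mu$ generates the pullback of $M$ to $D_W$. If $k'=k\times k$ and $r=(r_1,r_2)$, then
\begin{equation}\label{Qsplit}
Q_r=\P^1_R\setminus\big(\{r_1=\mu_1=0\}\cup\{r_2=\mu_2=0\}\big).
\end{equation}

\begin{lemma}\label{param}
Let $\alpha$ be a section of $X_\gamma$ with $\alpha(u)$ the node, so that $\alpha=(r:1)$ with $r\in\fm R'$ and $\Nm(r)=x$. Then
\[
\rho:Q_r\to X_\gamma,\qquad \mu\mapsto(r\bar\mu^2:\mu\bar\mu),
\]
identifies $Q_r$, as a sheaf over $U$, with the fiber of $X_\gamma\to\sD$ through $\alpha=\rho(1)$.
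\end{lemma}

\begin{proof}
The sheaves involved satisfy \'etale descent, so we may assume $k'=k\times k$. Then $\rho(\mu_1:\mu_2)=(r_1\mu_2^2:r_2\mu_1^2:\mu_1\mu_2)$, which is a morphism by \eqref{Qsplit}. We check the claim over the three standard charts of $\{z_1z_2=xw^2\}$.

In the chart $w=1$, a section lies in the fiber if and only if $(z_1,z_2)=(\lambda r_1,\lambda^{-1}r_2)$ for a unit $\lambda$. The preimage of this chart is $\{\mu_1\mu_2\neq0\}$, and $\rho$ is given there by $\lambda=\mu_2/\mu_1$. The chart $z_1=1$ is the affine line with coordinate $w$. A $W$-point of it lies in the fiber if and only if $r_1$ is a unit on $W$. Its preimage is $\{r_1\mu_2\neq0\}$, and $\rho$ is given there by $w=\mu_1/(r_1\mu_2)$. The third chart is symmetric.
\end{proof}

These formulas also describe $\rho$ over a geometric point of $\{x=0\}\subset U$. If $r_1$ and $r_2$ both vanish there, the fiber of $Q_r$ is $\mathbb G_m$. If only one of them vanishes, the fiber is $\A^1$, and $\rho$ maps it isomorphically onto the complement of the node in one of the two lines.

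\subsection{Fibers with at least three components}

\begin{lemma}\label{model}
Suppose that the geometric fiber over $c$ has at least three components, and let $\alpha$ be a section of $X_\gamma$. Then $X$ is obtained from a smooth projective surface $X_0\to C$ by successively blowing up closed points lying over a nonempty finite set $\Sigma_0\subset X_{0,c}$, each point of which is blown up, in such a way that one of the following holds.
\begin{enumerate}[label=$(\mathrm{\Alph*})$]
\item The fiber $X_{0,c}$ is smooth, and either $\Sigma_0$ has at least two geometric points or $\alpha$ maps $\{x=0\}$ into $\Sigma_0$.
\item The fiber $X_{0,c}$ is a pair of conjugate lines, and either $\Sigma_0$ contains a smooth point of it or $\alpha$ maps $\{x=0\}$ to the node.
\end{enumerate}
\end{lemma}

\begin{proof}
A reducible geometric fiber contains a $(-1)$-curve. If two such curves meet, their sum has square zero, so they make up the whole fiber. Hence, as long as there are at least three components, the $(-1)$-curves are disjoint and can all be contracted over $k$. We arrive at a surface $X_1$ whose geometric fiber over $c$ has at most two components. Let $\Sigma_1\neq\emptyset$ be the image in $X_1$ of the exceptional locus.

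If $X_{1,c}$ is smooth and $\Sigma_1$ has at least two geometric points, we are in case (A). If $X_{1,c}$ is smooth and $\Sigma_1$ is a single rational point, we replace $X_1$ by its blowup at that point. So we may assume that the geometric fiber of $X_1$ consists of two lines $F_1,F_2$, and still $\Sigma_1\neq\emptyset$.

Suppose that $\Sigma_1$ contains a smooth point of the fiber, say on $F_1$. If the lines are conjugate we are in case (B). If not, contracting $F_2$ leads to case (A).

Suppose finally that $\Sigma_1$ is the node. The proper transforms of $F_1,F_2$ in $X_{k^s}$ are then disjoint. As $U_{k^s}$ is local, its image misses one of them, say that of $F_1$. If the lines are conjugate, it misses both by $(*)$, and we are in case (B). If not, contracting $F_2$ leads to case (A).
\end{proof}

\section{The special case of fibers with two components}\label{s-two}

We first study $Q_r$ by itself. In Propositions \ref{pic} and \ref{naive}, $U=\Spec R$ may be any regular henselian local $k$-scheme, $k'$ any quadratic \'etale $k$-algebra, and $r$ any element of $R'$. Reduction of $\mu$ modulo $I$ gives a map
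\[
\epsilon:Q_r(U)\to(R'/I)^\times/R^\times.
\]

\subsection{A genuine homotopy invariant}
The use of line bundles trivialized along a boundary is modelled on the relative Picard groups of Suslin and Voevodsky \cite{SV}. It is essential here to keep the groupoid, since its sheaf of isomorphism classes need not be $\A^1$-invariant.

\begin{proposition}\label{pic}
If $\mu\simeq\nu$ in $Q_r$, then $\epsilon(\mu)=\epsilon(\nu)$.
\end{proposition}

\begin{proof}
For $W\in Sm/U$, let $\sP(W)$ be the groupoid of pairs $(M,\sigma)$, where $M$ is a line bundle on $W$ and $\sigma$ is a trivialization of its pullback to $D_W$. This is a Nisnevich stack.

We claim that pullback $\sP(W)\to\sP(\A^1_W)$ is an equivalence. As $W$ is regular, pullback is an equivalence between the groupoids of line bundles on $W$ and on $\A^1_W$. The scheme $D_W$ is smooth over $D$, hence reduced, so every unit on $\A^1_{D_W}$ comes from $D_W$. Therefore, for a line bundle $M$ on $W$, every trivialization of $M$ over $\A^1_{D_W}$ is pulled back from a unique trivialization over $D_W$. This proves the claim.

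Thus the nerve of $\sP$ is an $\A^1$-local space over $U$, and $\Hom_{\sH(U)}(U,\sP)$ is the set of isomorphism classes of $\sP(U)$. Since $R$ is local, this set is $(R'/I)^\times/R^\times$. The morphism $Q_r\to\sP$ given by $(M,\mu)\mapsto(M,\mu|_{D_W})$ induces $\epsilon$.
\end{proof}

\subsection{Construction of homotopies}
When the two lines are conjugate, linear homotopies acquire base points. The following polynomial replaces them.

\begin{lemma}\label{poly}
Let $k'/k$ be a separable quadratic field extension. Let $A$ be the ring of polynomial functions on the $k$-vector space $k'$, so that $A\otimes_kk'=k'[z,\bar z]$ and $\Nm=z\bar z\in A$. There is an element $\Phi\in A\otimes_kk'$, unimodular over $A$, such that $\Phi\equiv1+z \pmod{\Nm}$.
\end{lemma}

\begin{proof}
Choose $\omega\in k'\setminus k$ with $\omega+\bar\omega=1$. Let $p,q\in A$ be the coordinates of $1+z+\omega\bar\omega\Nm$ in a basis of $k'$, and let $J=(p,q)$. Then
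\[
J\otimes k'=\big(z-\bar z,\ (1+\omega z)(1+\bar\omega z)\big).
\]
So $J$ is a maximal ideal with residue field $k'$. It contains $g=(1-\omega^2\Nm)(1-\bar\omega^2\Nm)\in A$. Since $\omega^2-\bar\omega^2=\omega-\bar\omega\neq0$, the two conjugate factors of $g$ are comaximal, and
\[
A/(g)\cong k'[z,\bar z]/(1-\omega^2z\bar z)=k'[z,z^{-1}].
\]
This is a principal ideal domain, so $J=(g,e)$ for some $e\in A$. Replacing $e$ by $(1-g)e$, we get $(g,e)\equiv(1,0)\pmod\Nm$.

Write $\binom pq=P\binom ge$ with $P$ a $2\times2$ matrix over $A$. Both pairs are bases of $J/J^2$, so $\det P$ is nonzero modulo $J$. We may multiply $e$ by any element of $A$ whose class modulo $g$ is a nonzero constant in $k'$. In this way we arrange that $\det P\equiv1\pmod J$. For $a,b\in A$, adding $\binom ab\,(e,\,-g)$ to $P$ does not change $P\binom ge$, and it adds $aq-bp$ to $\det P$. So we can make $\det P=1$. The first column of $P$ is then unimodular and congruent to $\binom pq$ modulo $\Nm$. Let $\Phi$ be the element with these coordinates.
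\end{proof}

\begin{proposition}\label{naive}
If $\mu,\nu\in Q_r(U)$ and $\epsilon(\mu)=\epsilon(\nu)$, then $\mu$ and $\nu$ are chain homotopic in $Q_r$.
\end{proposition}

\begin{proof}
Any element of $R'[t]$ which is unimodular over $R[t]$ and invertible modulo $I$ defines a homotopy in $Q_r$. Since $R$ is henselian, either $R'=R\times R$ or $R'$ is local.

Let $R'=R\times R$ and $I=I_1\times I_2$. If $\mu_1$ is not a unit, then $I_1=R$ and $\mu_2$ is a unit, and the homotopy $(\mu_1+t,\mu_2)$ turns $\mu_1$ into a unit without changing $\epsilon$. So we may assume that all $\mu_i,\nu_i$ are units and, after scaling, that $\mu\equiv\nu\pmod I$. Now use the homotopies $(\mu_1+t(\nu_1-\mu_1),\mu_2)$ and $(\nu_1,\mu_2+t(\nu_2-\mu_2))$, as in \cite{BS2}.

Let $R'$ be local, so that $k'$ is a field and unimodular elements of $R'$ are units. If $I=R'$, then $Q_r=\P^1_R$ and there is nothing to prove. Otherwise $I\subset\fm R'$. Multiplication by a unit of $R'$ is an automorphism of $Q_r$, so we may assume $\mu=1$ and $\nu=1+\delta$ with $\delta\in I$. Take $\Phi$ from Lemma \ref{poly}. The map $z\mapsto\Phi(z)-1$ is an endomorphism of the affine plane over $k$ which fixes the origin and is \'etale there. By Hensel's lemma, $\Phi(z_0)=1+\delta$ for some $z_0\in\fm R'$. The congruence satisfied by $\Phi$ shows that $\delta$ is a unit multiple of $z_0$, so $z_0\in I$. Hence $\Phi(tz_0)$ is unimodular and congruent to $1$ modulo $I$. It is a homotopy from $\mu$ to $\nu$.
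\end{proof}

\begin{proposition}\label{ghost}
Let $U$ be a test scheme and $r\in\fm R'$. Let $Z\subset U$ be the reduced closed subscheme on which both coordinates of $r$ vanish. For $\mu,\nu\in Q_r(U)$ the following are equivalent:
\begin{enumerate}[label=$(\roman*)$]
\item $\mu\approx\nu$ in $Q_r$;
\item $\mu|_Z=\nu|_Z$ in $Q(Z)$;
\item $\mu$ and $\nu$ agree in $\sS^2(Q_r)(U)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The geometric fibers of $Q_r$ over $Z$ are $\mathbb G_m$, so (i) implies (ii) by Example \ref{rigid}. Clearly (iii) implies (i).

Assume (ii). As $I\subset\fm R'$, both $\mu$ and $\nu$ are units of $R'$. So we may assume $\mu=1$ and $\nu=1+\delta$, where $\delta\in R'$ vanishes on $Z$. The open subschemes
\[
V_1=\{\Nm(1+t\delta)\neq0\},\qquad V_2=\A^1_{U\setminus Z}
\]
cover $\A^1_U$, and $V_1$ contains the sections $t=0,1$. Consider $1+t\delta\in Q_r(V_1)$ and $1\in Q_r(V_2)$.

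Let $\tilde R$ be the henselization of $\A^1_U$ at a point of $V_2$. Then either $r$ is a unit of $\tilde R'$, or $\tilde R'=\tilde R\times\tilde R$ and one component of $r$ is a unit. In both cases the target of $\epsilon$ over $\tilde R$ is trivial. By Proposition \ref{naive}, the stalks of $\sS(Q_r)$ on $V_2$ are singletons. So our two sections glue to an element of $\sS(Q_r)(\A^1_U)$, which joins $\mu$ to $\nu$.
\end{proof}

\subsection{Application to ruled surfaces}

\begin{theorem}\label{two}
Let $\pi:X\to C$ be as in Section \ref{s-geom}, $U$ a test scheme and $\alpha,\beta\in X(U)$. Suppose that $\gamma=\pi\alpha$ is dominant and that the geometric fiber over $\gamma(u)$ has two components.
\begin{enumerate}[label=$(\alph*)$]
\item Suppose that $\alpha(u)$ is not the node. If $\alpha,\beta$ agree in $\sL(X)(U)$, they are homotopic.
\item Suppose that $\alpha(u)$ is the node, and use the notation of Lemma \ref{param}. Then $\alpha,\beta$ agree in $\pz(X)(U)$ if and only if they agree in $\sS(X)(U)$, if and only if $\beta=\rho(\mu)$ with $\epsilon(\mu)=1$. They agree in $\sL(X)(U)$ if and only if they agree in $\sS^2(X)(U)$, if and only if $\beta=\rho(\mu)$ with $\mu|_Z=1$ in $Q(Z)$.
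\end{enumerate}
\end{theorem}

\begin{proof}
(a) By Lemma \ref{overU}, $\beta$ is a section of $X_\gamma$ with the same image in $\sD(U)$ as $\alpha$. By $(*)$, the algebra $k'$ is split. So $\alpha(u)$ and $\beta(u)$ miss the same line, say $\{z_1=x=0\}$. Both sections then lie in the affine line $\{z_1\neq0\}\subset X_\gamma$.

(b) By Lemmas \ref{overU}, \ref{fiber} and \ref{param}, agreement in $\pz(X)(U)$ (respectively, in $\sL(X)(U)$) implies that $\beta=\rho(\mu)$ with $\mu\simeq1$ (respectively, $\mu\approx1$) in $Q_r$. Now apply Propositions \ref{pic}, \ref{naive} and \ref{ghost}, and Lemma \ref{overU}(b).
\end{proof}

If $k'$ is split, then $\rho(\mu)=(\lambda r_1:\lambda^{-1}r_2:1)$ with $\lambda=\mu_2/\mu_1$, and $\mu\mapsto\lambda$ identifies $(R'/I)^\times/R^\times$ with the group of units of $R/(\sqrt{(r_1)}+\sqrt{(r_2)})$. So Theorem \ref{two}(b) becomes \eqref{criteria}.

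\begin{example}\label{counter}
Suppose that some geometric fiber of $\pi$ has two components. Let $k_1/k$ be a finite separable extension over which both are defined. Over $k_1$, the surface has the local form $z_1z_2=xw^2$, and $O$ is the henselization of $k_1[x]$ at the origin. Let $U$ be the henselization of $\Spec k_1[a,b]$ at the origin, which is a test scheme over $k$. Put
\[
r_1=b,\qquad r_2=b-a^2,\qquad \lambda=1+a,
\]
and define $\gamma$ by $x\mapsto r_1r_2$. Then $\sqrt{(r_1)}+\sqrt{(r_2)}=(a^2,b)$, while $\sqrt{(r_1,r_2)}=(a,b)$. Hence $(r_1:r_2:1)$ and $(\lambda r_1:\lambda^{-1}r_2:1)$ agree in $\sL(X)(U)$ but not in $\pz(X)(U)$. Therefore $\pz(X)$ is not $\A^1$-invariant.
\end{example}

\begin{remark}\label{error}
Example \ref{counter} contradicts \cite[Theorems 1.2 and 1.5(b)]{BS1}. The discrepancy comes from Claim 2 in the proof of \cite[Proposition 5.3]{BS1}. In the notation used there, $\Spec R[S]$ is covered by the complement $V_1$ of $\{r_0/r=1+\delta S=0\}$ and by $V_2=\{r\neq0\}$. The homotopy on $V_1\cap V_2$ is given by $(1+\delta S)^{-1}(1-T)+T$. However, $1+\delta S$ is in general not invertible on $V_1\cap V_2$, and this map to $\P^1$ is undefined where $1+\delta S=1-T=0$. Homotopies exist locally on the overlap, which suffices for equality in $\sS^2(X)$. But the criterion \cite[Lemma 2.6]{BS1} for equality in $\pz(X)$ needs a chain homotopy on the whole overlap.
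\end{remark}

\section{Geometrically rational surfaces}\label{s-rat}

In this section $X$ is a smooth projective surface with $X_{\bar k}$ rational. Koll\'ar \cite{Kollar2} lifts $R$-equivalence on such varieties over a henselian discrete valuation ring, by smoothing combs in the manner of \cite{GHS}. The resulting families of curves have reducible closed fibers, and so do not directly give homotopies over the ring. We adapt his method by placing the whole comb, with a high multiplicity, over the point at infinity of the homotopy parameter.

We use the following standard fact from deformation theory (see \cite[I.2 and II.1.7]{Kollar}). Let $\sC\to B$ be a flat projective family of curves over a noetherian $k$-scheme, and let $\Delta$ be a union of disjoint sections in its smooth locus. Let $\mathbf M$ be the $B$-scheme of morphisms $\sC\to X$ with prescribed restriction to $\Delta$. Then its complete local ring at $h:\sC_b\to X$ is the quotient of a power series ring over $\widehat\sO_{B,b}$ in $h^0$ variables by an ideal with $h^1$ generators, where $h^i=\dim H^i(\sC_b,h^*T_X(-\Delta))$.

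\begin{theorem}\label{lifting}
Let $R$ be a noetherian henselian local $k$-algebra with residue field $\kappa$. Let $f:\A^1_\kappa\to X$ be a morphism and let $\alpha,\beta\in X(R)$ lift $f(0),f(1)$. Then $f$ lifts to a homotopy $\A^1_R\to X$ from $\alpha$ to $\beta$.
\end{theorem}

\begin{proof}
Extend $f$ to $\P^1_\kappa$, with coordinate $t=1/\tau$, and put $p=f(\infty)$.

\smallskip\noindent\emph{Step 1: a comb at infinity.} Over $\bar\kappa$ there is a very free rational curve through $p$ \cite[IV.3.9]{Kollar}. The scheme of very free morphisms $(\P^1,0)\to(X_\kappa,p)$ is smooth. So it has a point over a finite separable extension $\kappa'=\kappa[\theta]/(G)$, where $G$ is monic and $G(0)\neq0$. Lift $G$ to a monic polynomial over $R$. Let $Y$ be the blowup of $\P^1_R\times_R\P^1_R$, with coordinates $(t,\theta)$, along $\tau=G(\theta)=0$. It is smooth over $R$.

On $Y_\kappa$ let $H\cong\P^1_\kappa$ be the curve $\theta=0$, and let $\Gamma$ be the fiber over $t=\infty$. Then $\Gamma$ is a comb, whose handle is the $\theta$-line and whose teeth form the exceptional curve $\P^1_{\kappa'}$. It meets $H$ in one point $o$, on the handle. Let $g_0:\Gamma\to X$ contract the handle to $p$ and be the very free curve on the teeth. Filtering by teeth and handle, we see that
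\begin{equation}\label{vanish}
H^1(\Gamma,g_0^*T_X(-o))=0.
\end{equation}
The vanishing persists if we also subtract a smooth geometric point of a tooth.

\smallskip\noindent\emph{Step 2: a general formal smoothing.} Put $\Lambda=\kappa[[\tau]]$ and $F=\kappa((\tau))$. Let $Y_\Lambda$ be the base change of $Y_\kappa$ along $\Spec\Lambda\to\P^1_\kappa$. Let $\mathbf M'$ be the $\Lambda$-scheme of morphisms $Y_\Lambda\to X$ which equal $f$ along $H$. By \eqref{vanish} it is smooth at $g_0$, so $g_0$ lifts to some $g\in\mathbf M'(\Lambda)$. The generic fiber of $Y_\Lambda$ is $\P^1_F$, and $H^1(\P^1_F,g^*T_X(-2))=0$ by semicontinuity and the last sentence of Step 1. Hence the morphism
\[
\mathbf M'_F\to f^*T_X\otimes F\cong\A^2_F,\qquad g\mapsto v:=\partial_\theta g|_{\theta=0},
\]
is smooth at $g$. The lifts of $g_0$ form a $\tau$-adically open subset of $\mathbf M'(F)$. By the implicit function theorem, the corresponding vectors $v$ fill out a set with nonempty interior in $F^2$. We can therefore choose $g$ so that the coordinates of $v$, in a rational frame of $f^*T_X$, are linearly independent over $\kappa(\tau)$. Note that $v\in f^*T_X\otimes\Lambda$.

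Put $E_H=f^*T_X(-[0]-[1])$. We have
\[
H^1(H,E_H)=(E_H\otimes F)\big/\big(E_H\otimes\Lambda+H^0(\A^1_\kappa,E_H)\big).
\]
We claim that the classes of $t^iv$, $i\geq1$, span this space. By Serre duality, a nonzero linear form on it is $\xi\mapsto\operatorname{Res}_\infty\langle\psi,\xi\rangle$ for some nonzero $\psi\in H^0(H,E_H^\vee\otimes\Omega^1_H)$. By the choice of $v$, the element $\langle\psi,v\rangle\in\Lambda\,d\tau$ is nonzero. So $t^i\langle\psi,v\rangle$ has nonzero residue for some $i\geq1$, which proves the claim. Fix $n\geq1$ such that $tv,\dots,t^nv$ span.

\smallskip\noindent\emph{Step 3: a family of curves.} Let $B=\Spec R[s_1,\dots,s_n]$ and let $b$ be the origin of its closed fiber. Let $\sC\subset Y_B$ be the inverse image of the divisor of bidegree $(n,1)$ with affine equation
\[
\theta=s_1t+\dots+s_nt^n.
\]
It is a relative Cartier divisor, so it is flat and projective over $B$. Its open part $\{t\neq\infty\}$ is $\A^1_B$. The fiber $\sC_b=H+n\Gamma$ is the scheme-theoretic union of $H$ and $n\Gamma$. The morphisms $f$ and $g|_{n\Gamma}$ agree on $H\cap n\Gamma$, so they glue to $h_0:\sC_b\to X$.

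Let $\mathbf M$ be the $B$-scheme of morphisms $\sC\to X$ equal to $\alpha,\beta$ on the sections $t=0,1$. It suffices to prove that $\mathbf M$ is smooth over $R$ at $h_0$. Indeed, $h_0$ then lifts to an $R$-point of $\mathbf M$, whose restriction to $\{t\neq\infty\}$ is the required homotopy.

Put $E=h_0^*T_X(-[0]-[1])$. The kernel of $E\to E_H$ is $E(-H)|_{n\Gamma}$, which is a successive extension of copies of $g_0^*T_X(-o)$. So $H^1(\sC_b,E)=H^1(H,E_H)$ by \eqref{vanish}. By the fact recalled above, it is enough to show that the tangent space of $\mathbf M\otimes_R\kappa$ at $h_0$ has dimension at most $h^0(E)+n-h^1(E)$. For then the $h^1(E)$ local equations of $\mathbf M$ have independent linear terms over $\kappa$.

\smallskip\noindent\emph{Step 4: the tangent space.} A tangent vector consists of $(\sigma_i)\in\kappa^n$ and an extension $h$ of $h_0$ to the curve over $\kappa[\eta]/(\eta^2)$ defined by $s_i=\eta\sigma_i$. The tangent vectors with all $\sigma_i=0$ form the space $H^0(E)$. The complete local ring of the deformed curve at $o$ is
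\[
\kappa[[\tau,\theta]][\eta]\big/\big(\eta^2,\ \theta\tau^n-\eta\textstyle\sum_i\sigma_i\tau^{n-i}\big).
\]
In formal coordinates at $p$, we can write $h=g(\tau,\theta)+\eta g'(\tau,\theta)$ for some pair $g'$ of power series. After inverting $\tau$ we have $\theta=\eta\sum\sigma_it^i$, and hence
\[
h=f+\eta\Big(\sum_i\sigma_it^iv+g'(\tau,0)\Big).
\]
On the other hand, $h|_{t\neq\infty}$ is a first-order deformation of $f|_{\A^1}$ fixing the values at $0$ and $1$. So the coefficient of $\eta$ is the expansion at infinity of an element of $H^0(\A^1_\kappa,E_H)$. Therefore $\sum\sigma_it^iv$ is zero in $H^1(H,E_H)$. By the choice of $n$, this confines $(\sigma_i)$ to a subspace of codimension $h^1(E)$, as required.
\end{proof}

\begin{corollary}\label{rational}
We have $\sS(X)=\pz(X)=\sL(X)$.
\end{corollary}

\begin{proof}
For a field $K\supset k$, chain homotopy $\sim$ on $X(K)$ is $R$-equivalence, as $X$ is proper. By Theorem \ref{lifting}, reduction gives a bijection $\sS(X)(U)\to X(\kappa)/{\sim}$ for every test scheme $U$. We also use that $R$-equivalence specializes: if $V$ is an excellent discrete valuation ring, two points of $X(V)$ which are $R$-equivalent over the fraction field are so over the residue field \cite[Th\'eor\`eme 6.1]{CT}.

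Let $\xi\in\sS(X)(\A^1_U)$. At every point $w$ of $\A^1_U$, the germ of $\xi$ has a value in $X(\kappa(w))/{\sim}$, and these values are compatible with \'etale pullback. Represent the value at the generic point of $\A^1_\kappa$ by a morphism $f:\P^1_\kappa\to X$. Let $i\in\{0,1\}$, and represent $\xi$ by a morphism $g:W\to X$ on a Nisnevich neighborhood $(W,w)$ of $(u,i)$. Then $f$ and $g$ are $R$-equivalent over the fraction field of the discrete valuation ring $\sO_{W_\kappa,w}$. So $g(w)\sim f(i)$. As $f(0)\sim f(1)$, the sections $\xi(0)$ and $\xi(1)$ have the same image in $X(\kappa)/{\sim}$, and hence are equal. Thus $\sS(X)=\sS^2(X)=\sL(X)$, and we conclude by \eqref{epis}.
\end{proof}

\section{The general case}\label{s-gen}

\begin{proposition}\label{three}
In the setting of Notation \ref{setup}, suppose that $\gamma$ is dominant and that the geometric fiber over $c$ has at least three components. If $\alpha\approx\beta$ in $X_\gamma$, then $\alpha$ and $\beta$ are joined by a single homotopy in $X_\gamma$.
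\end{proposition}

\begin{proof}
Choose $X\to X_0$ as in Lemma \ref{model}. It is the blowup of an ideal $\sI_0$ with zero set $\Sigma_0$. In case (A), let $Y=X_{0,\gamma}\cong\P^1_R$ and let $\rho$ be the identity. In case (B), the image of $\alpha(u)$ in $X_0$ is the node by $(*)$, and we let $\rho:Y=Q_r\to X_{0,\gamma}$ be given by Lemma \ref{param}. In both cases $Y$ is an open subscheme of $\P^1_R$ containing $\P^1_{R[1/x]}$. Put $\sI=\sI_0\sO_Y$. The sheaf $Y^{\sI}$ is $X_\gamma$ in case (A), and it is the fiber of $X_\gamma\to X_{0,\gamma}\to\sD$ through $\alpha$ in case (B). By Lemma \ref{fiber}, $\alpha\approx\beta$ in $Y^{\sI}$.

Let $\fp$ be a prime of height one containing $x$. We check the hypothesis of Lemma \ref{dvr} over $R_\fp$. In case (A), the set $\Sigma$ is the inverse image of $\Sigma_0$, so it has at least two geometric points or contains $\alpha(\fp)$. In case (B) we use the description of $\rho$ following Lemma \ref{param}. If $\alpha(\fp)$ maps to the node, then $Y$ omits two geometric points of the fiber over $\fp$. If not, then $\Sigma_0$ contains a smooth point of $X_{0,c}$, and hence one on each of the two conjugate lines. The ideal $\sI$ then has a nonempty finite zero set on $Y_{R_\fp}$, along which it is not invertible. Together with the point omitted by $Y$, this gives at least two geometric points of $\Sigma$.

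Choose a coordinate $y$ on $\P^1_R$ with $y(\alpha)=0$. By Lemma \ref{dvr}, $\alpha$ and $\beta$ agree in $\P^1_R$ at every generic point of $\{x=0\}$. So they agree at $u$, and $y(\beta)\in\sqrt{xR}$. It follows that $y=t\,y(\beta)$ defines a morphism $h:\A^1_U\to Y$. By Lemma \ref{dvr} again, $\rho h$ lifts to $X$ over each $R_\fp$. By Lemma \ref{purity}, it lifts to $X$. The lift joins $\alpha$ to $\beta$, by uniqueness of lifts.
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{main} and \ref{main2}]
If $X_{\bar k}$ is rational, all the assertions follow from Corollary \ref{rational}. Otherwise let $\pi:X\to C$ be the ruling. The morphisms in Theorem \ref{main2} are epimorphisms between quotients of $X$, so it suffices to compare the equivalence relations they define on $X(U)$, for $U$ a test scheme.

Let $\alpha,\beta\in X(U)$ agree in $\sL(X)(U)$. By Lemma \ref{overU}, they lie over the same $\gamma$ and $\alpha\approx\beta$ in $X_\gamma$. By Lemma \ref{trivial}, Theorem \ref{two}(a) and Proposition \ref{three}, they are chain homotopic, except possibly when $\gamma$ is dominant and $\alpha(u)$ is the node of a fiber with two geometric components. In that case Theorem \ref{two}(b) shows that they agree in $\sS^2(X)(U)$, and that they are chain homotopic if they agree in $\pz(X)(U)$. This proves Theorem \ref{main2}.

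If no geometric fiber has exactly two components, the exceptional case does not occur. Then $\sS(X)=\pz(X)=\sL(X)$, which is $\A^1$-invariant. If some geometric fiber has exactly two components, $\pz(X)$ is not $\A^1$-invariant by Example \ref{counter}.
\end{proof}

We end by showing that Corollary \ref{cor} needs its hypothesis on the characteristic.

\begin{proposition}\label{charp}
Over every algebraically closed field $k$ of characteristic $p>0$, there is a smooth projective surface $X$ which is not birationally ruled and for which $\pz(X)$ is not $\A^1$-invariant.
\end{proposition}

\begin{proof}
Let $C$ be an elliptic curve, let $\xi\in k(C)\setminus k(C)^p$, and let $m\geq3$ be prime to $p$. The curve $v^m=w^p+\xi$ over $k(C)$ is geometrically integral and regular, but it is not smooth at $v=0$. Its regular completion has a single point at infinity, which is rational and hence smooth. Let $X_0\to C$ be a smooth projective model. A ruling of $X_0$ would have to coincide with this fibration, whose generic fiber is not smooth. So $X_0$ is not birationally ruled.

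Let $C'\to C$ correspond to $k(C)^{1/p}$. Over $k(C')$ the curve is normalized by $v=y^p$, $w=y^m-\xi^{1/p}$. Over a dense open subset of $C'$, this gives a finite morphism $\P^1\times C'\to X_0\times_CC'$, which is an isomorphism away from the section $y=0$ and is bijective on field-valued points. It is therefore bijective on points with values in normal $C'$-schemes lying over that open subset.

Let $c\in C$ be a general point, with uniformizer $x$, and let $X$ be the blowup of $X_0$ at the point at infinity of the fiber over $c$. Let $\gamma:U\to C$ be dominant with $\gamma(u)=c$, and suppose that it factors through $C'$. Then the sheaf $X_\gamma$ is $(\P^1_U)^{\sI}$, where $\sI$ is the ideal of $\{x=0,\ y=\infty\}$. This is the same sheaf as for the blowup of $C\times\P^1$ at $(c,\infty)$. Now take $U$ and $\lambda$ as in Example \ref{counter}, but with $r_1=b^p$ and $r_2=(b-a^2)^p$. The morphism $\gamma$ given by $x\mapsto r_1r_2$ factors through $C'$, and the two ideals in \eqref{criteria} are unchanged. Hence we get two sections of $X_\gamma$ which agree in $\sS^2(X_\gamma)(U)$ but are not related by $\simeq$. By Lemma \ref{overU}, $\pz(X)\to\sL(X)$ is not injective.
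\end{proof}

\end{document}
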